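\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\hypersetup{colorlinks,linkcolor=blue,urlcolor=blue,citecolor=blue}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OSp}{\mathrm{OSp}}
\newcommand{\tG}{\widetilde G}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\bS}{\mathbb S}
\newcommand{\fS}{\mathfrak S}
\newcommand{\g}{\mathfrak g}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\HH}{\mathcal H}
\newcommand{\sX}{\mathsf X}
\newcommand{\sD}{\mathsf D}
\newcommand{\x}{\mathbf x}
\newcommand{\qU}{\mathbf U}
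\newcommand{\Ex}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\str}{str}

\title[Dualities and characters of supergroups]
{Schur--Brauer dualities and irreducible characters of classical supergroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We express the irreducible characters of the general linear and orthosymplectic
supergroups, in every odd characteristic $p$, in terms of $p$-Kazhdan--Lusztig
polynomials of classical affine Weyl groups. The Schur--Brauer dualities for these
supergroups can fail in positive characteristic. We prove that they always hold on a
nonzero tensor ideal. The indecomposable modules in this ideal have the universal
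characters of indecomposable tilting modules for ordinary classical groups, and they
determine all composition multiplicities of Verma modules. For the quantum general
linear supergroup at a root of unity of odd order, we obtain a character formula in
terms of ordinary affine Kazhdan--Lusztig polynomials.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
A double centralizer property allows one to move a multiplicity problem from one algebra
to another. Schur duality, Howe duality and the first fundamental theorem of invariant
theory are the basic examples. Luo and Xu \cite{LX22} constructed such dualities for
quantum Schur algebras of all finite types, and for pairs of $\imath$quantum groups of
type AIII/IV. Their work belongs to a program which grew out of one application: the
use of $\imath$Schur duality by Bao and Wang \cite{BW18} to find the irreducible
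characters of orthosymplectic Lie superalgebras. The present paper is about that
character problem in positive characteristic and at roots of unity.

In characteristic zero, the finite-dimensional irreducible characters were found by
Serganova \cite{Se96} and Brundan \cite{Br03} for $\mathfrak{gl}$, and by Gruson and
Serganova \cite{GS10} for $\mathfrak{osp}$. The problem for category $\mathcal O$ was
solved in \cite{CLW15,BW18,Bao17}.

\subsection{}
For a reductive group in characteristic $p$, Riche and Williamson \cite{RW22} proved
that the characters of indecomposable tilting modules are given by
$p$-Kazhdan--Lusztig polynomials, for every $p$. Sobaje \cite{So20} showed how to
recover the irreducible characters from them.

For the supergroups $\GL$ and $\OSp$ in characteristic $p$, one has a classification of
the simple modules, Steinberg tensor product theorems and linkage principles (see
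\cite{Do01,BK03,Ku06,SW08,MZ18}). As far as we know, there has been no character
formula in arbitrary rank, even for large $p$.

In characteristic zero, one route to characters goes through diagram algebras. The
projective modules are summands of tensor spaces, they are cut out by primitive
idempotents of (walled) Brauer algebras, and their characters can be computed by lifting
these idempotents \cite{BS12,CW12,CH17}. This route depends on the first fundamental
theorem. Coulembier, Etingof, Kleshchev and Ostrik \cite{CEKO23} showed that in
characteristic $p$ the theorem is false already for the general linear supergroup.

\subsection{}
Our first main result restores the part of the duality that is needed. Let $V$ be a
superspace of dimension $(m|n)$ over an algebraically closed field of characteristic
$p>2$, and let $G$ be $\GL(V)$ or $\OSp(V)$. Let $G_0$ be the identity component of the
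even subgroup, and $\St_r$ its $r$-th Steinberg module. Denote by $\cP_r$ the class of
direct summands of the modules $\ind_{G_0}^G(\St_r\otimes T)$ with $T$ tilting. We prove
the following (see Theorem~\ref{duality}).

\begin{quote}
\emph{For all sufficiently large $r$, the modules in $\cP_r$ are summands of tensor
spaces, and every $G$-homomorphism between tensor spaces which factors through one of
them is a linear combination of (walled) Brauer diagrams.}
\end{quote}
The bound on $r$ depends only on $G$ and $p$, and not on the degrees of the tensor
spaces.

\subsection{}
Our second main result is the character formula. Let $M(\mu)$ and $L(\lambda)$ be the
Verma modules and the simple highest weight modules of the distribution algebra of $G$.
Theorem~\ref{main} writes every multiplicity $[M(\mu):L(\lambda)]$ as an explicit
integral combination of the Weyl multiplicities of a single indecomposable tilting
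module for $\GL_N$ or $\SO_N$. Here $N$ is large and $N\equiv m-n \pmod p$. By
\cite{RW22}, this expresses the irreducible characters of $G$ in terms of
$p$-Kazhdan--Lusztig polynomials.

For $\GL(V)$ the combination has one term. Thus each $[M(\mu):L(\lambda)]$ is a
decomposition number of a symmetric group (see Corollary~\ref{typeA}). For the quantum
supergroup of $\mathfrak{gl}_{m|n}$ at a root of unity of odd order $\ell\geq3$, we show
that the composition multiplicities of Kac modules are decomposition numbers of Hecke
algebras (see Theorem~\ref{quantum}). They are therefore given by the canonical basis
of the Fock space of $U_q(\widehat{\mathfrak{sl}}_\ell)$. This is a super analogue of
Lusztig's character formula in type A.

We do not make the various bounds explicit. We also do not treat characteristic $2$,
the remaining families of supergroups, or the quantum orthosymplectic case.

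\subsection{}
The proof starts from some blocks of symmetric groups in which the Specht modules
relevant to $V$ are easy to list. Fayers' irreducibility criterion \cite{Fa05} applies
to enough of them to show that every $G$-homomorphism becomes a combination of diagrams
after tensoring with a suitable module. We then use integration over the purely odd
space $G/G_{\ev}$ to show that one such module serves for all homomorphisms at once.

Several of the ideas used have earlier sources. Hemmer \cite{He06} proved that
irreducible Specht modules are signed Young modules. The symmetric group action in
\S\ref{twists} is in the spirit of imaginary Schur--Weyl duality \cite{KM17}. The
passage from $\GL$ to $\OSp$ through the space of bilinear forms follows \cite{DLZ18}.
Steinberg modules are used as splitting objects in \cite{BEO23,CEH22}. The way we
extract irreducible characters from modules near a high Steinberg weight is adapted
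from \cite{So20}.

\subsection{}
Section~\ref{sec2} constructs the Steinberg modules inside tensor superspace.
Section~\ref{sec3} proves the duality, and Section~\ref{sec4} the character formula.
Section~\ref{sec5} treats the quantum general linear supergroup.

\section{Steinberg modules in tensor superspace}\label{sec2}

\subsection{Supergroups and diagram maps}
Let $\kk$ be algebraically closed of characteristic $p>2$, and let $V=V_0\oplus V_1$
with $\dim V_0=m\geq1$ and $\dim V_1=n\geq1$. Put $\tG=\GL(V)$. In
Sections~\ref{sec2}--\ref{sec4}, the supergroup $G$ is either $\tG$ (type $\GL$), or the
stabilizer of a nondegenerate even supersymmetric form $B$ on $V$ (type $\OSp$, where
$n$ is even). Its even subgroup $G_{\ev}$ is $\GL_m\times\GL_n$ or
$\mathrm O_m\times\mathrm{Sp}_n$. The identity components of $G$ and $G_{\ev}$ are
denoted by $G^\circ$ and $G_0$.

A \emph{module} over one of these groups is a finite-dimensional rational supermodule
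on which $z=\id_{V_0}-\id_{V_1}$ acts as the parity operator. All homomorphisms are then
even. Nothing is lost, since any rational supermodule is the direct sum of one such
supermodule and the parity shift of another.

A \emph{tensor space} is a finite direct sum of tensor products of copies of $V$ and
$V^*$. Every $G$-module is a subquotient of a tensor space. The \emph{diagram maps}
between tensor spaces are those generated, under composition, tensor product and linear
operations, by the identity, symmetry, evaluation and coevaluation maps. In type $\OSp$
we also include the isomorphism $V\cong V^*$ given by $B$, and its inverse. We also speak
of diagram maps between images of diagram idempotents.

Let $\cB_d$ be $\kk\fS_d$ in type $\GL$, and the Brauer algebra with parameter $m-n$ in
type $\OSp$. The diagram endomorphisms of $V^{\otimes d}$ form the image of $\cB_d$.

We recall some facts about $\tG$ (cf. \cite{BK03,Ku06}). Its simple modules are
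determined by their highest weights, so their characters are linearly independent. The
polynomial modules of degree $d$ are the modules over the Schur superalgebra
$\End_{\fS_d}(V^{\otimes d})$. They are the subquotients of direct sums of copies of
$V^{\otimes d}$.

Raising matrix entries to the $p$-th power is a homomorphism $\tG\to\tG_{\ev}$. We write
$E^{(1)}$ for the pullback of a $\tG_{\ev}$-module $E$, and set
$$W=V_0^{(1)}\oplus V_1^{(1)},\qquad \chi=(\det V_0\otimes\det V_1)^{(1)}.$$
These modules are polynomial, and $\mathfrak{gl}(V)$ acts on them by zero. The algebra
$\kk[\tG]$ is obtained from the polynomial functions by inverting $\chi$. Hence every
$\tG$-module becomes polynomial after tensoring with a high power of $\chi$.

\subsection{Isolated partitions}
For a symmetric function $f$, let $f(V)$ be its image under the ring homomorphism which
sends the complete symmetric function $h_k$ to $\ch S^k(V)$. A partition $\nu$ is called
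a \emph{hook} if $\nu_{m+1}\leq n$. Let $S^\nu$ denote the Specht module and $s_\nu$ the
Schur function.

In characteristic zero, $V^{\otimes d}$ is the direct sum, over the hooks $\nu$ of size
$d$, of $S^\nu$ tensored with a simple $\tG$-module of character $s_\nu(V)$
\cite{BR87}. These characters are linearly independent, and $s_\nu(V)=0$ if $\nu$ is not
a hook. Let $\mathbb O$ be the ring of Witt vectors of $\kk$. Lifting an idempotent
$e\in\kk\fS_d$ to $\mathbb O\fS_d$ gives
\begin{equation}\label{chare}
\ch(eV^{\otimes d})=\sum_{\nu\text{ a hook}}\dim(eS^\nu)\,s_\nu(V).
\end{equation}

We call a hook $\nu$ \emph{isolated} if $S^\nu$ is irreducible over $\kk$ and is not a
composition factor of $S^{\pi}$ for any other hook $\pi$. In that case we choose a
primitive idempotent $e_\nu\in\kk\fS_d$ with $e_\nu S^\nu\neq0$, where $d=|\nu|$, and put
$\bS_\nu=e_\nu V^{\otimes d}$.

\begin{lem}\label{isolated}
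Let $\nu$ be isolated. Then $\bS_\nu$ is a simple $\tG$-module with character
$s_\nu(V)$. It is projective and injective in the category of polynomial modules. All
$\tG$-homomorphisms between $\bS_\nu$ and $V^{\otimes d}$, in either direction, are
diagram maps.
\end{lem}

\begin{proof}
The character is given by \eqref{chare}. In the image of $\mathbb O\fS_d$ on the
$\mathbb O$-form of $V^{\otimes d}$, consider the two-sided ideal generated by a lift of
$e_\nu$. It annihilates the Specht modules of all other hooks. It maps onto
$\End_{\mathbb O}(S^\nu_{\mathbb O})$, by irreducibility and Nakayama's lemma. So it is a
matrix algebra, and its unit is a central idempotent.

Let $\varepsilon$ be the reduction of this idempotent, and $A$ the image of $\kk\fS_d$.
Then $\varepsilon A\cong\End_\kk(S^\nu)$ and
$\varepsilon V^{\otimes d}\cong\bS_\nu\otimes S^\nu$. Being central in $A$, the element
$\varepsilon$ lies in the center of the commutant $\mathcal S$ of $A$, and
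$\varepsilon\mathcal S=\End_\kk(\bS_\nu)$. Thus $\bS_\nu$ is the simple module of a
simple direct factor of the Schur superalgebra. Finally,
$\varepsilon\End_{\tG}(V^{\otimes d})=\End_{\mathcal S}(\varepsilon V^{\otimes d})
=\varepsilon A$, which gives the last assertion.
\end{proof}

\subsection{Steinberg blocks}
Let $\alpha$ and $\beta$ be partitions with at most $m$ and $n$ parts. Denote by
$[\alpha|\beta]$ the hook whose first $m$ rows have lengths $n+\alpha_i$ and whose first
$n$ columns have lengths $m+\beta_j$. These are the hooks containing the rectangle
$(n^m)$. If $x_i$ and $y_j$ are the weights of $V_0$ and $V_1$ for the diagonal torus of
$\tG$, written multiplicatively, then \cite{BR87}
\begin{equation}\label{factor}
s_{[\alpha|\beta]}(V)=s_\alpha(x)\,s_\beta(y)\prod_{i,j}(x_i+y_j).
\end{equation}
Put $\varrho_m=(m-1,\ldots,1,0)$. For partitions $\sigma$ and $\tau$ with at most $m$ and
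$n$ parts, set
$$\kappa(\sigma,\tau)=[(p-1)\varrho_m+p\sigma\,|\,(p-1)\varrho_n+p\tau],
\qquad \kappa=\kappa(\emptyset,\emptyset).$$
A partition is called \emph{Carter} if the $p$-adic valuation of the hook lengths is
constant on each column.

We use the following theorem of Fayers \cite{Fa05}. Suppose that for each node of $\nu$
with hook length divisible by $p$, the valuation of the hook lengths is constant on its
row or constant on its column. Then $S^\nu$ is irreducible.

\begin{lem}\label{blocks}
\begin{itemize}
\item[(1)] The partition $\kappa$ is a $p$-core, and the hooks with $p$-core $\kappa$ are
exactly the $\kappa(\sigma,\tau)$.
\item[(2)] We have $s_{\kappa(\sigma,\tau)}(V)=s_\kappa(V)\,s_\sigma(x^p)\,s_\tau(y^p)$.
\item[(3)] If $\sigma$ and $\tau$ are Carter, then $S^{\kappa(\sigma,\tau)}$ is
irreducible.
\end{itemize}
\end{lem}

\begin{proof}
Represent a partition $\nu$ by beads at the integers $\nu_i-i+m-n$, $i\geq1$. The number
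of nonnegative beads minus the number of negative gaps is $m-n$. Moreover $\nu$ is a hook
if and only if these two numbers are at most $m$ and $n$. The $p$-core is determined by
the corresponding differences on the $p$ residue classes.

For $\kappa(\sigma,\tau)$ the nonnegative beads are $p(\sigma_i+m-i)$, and the negative
gaps are $-1-p(\tau_j+n-j)$. So $\kappa$ is a core. Its differences are $m$ on the class
of $0$, $-n$ on the class of $-1$, and zero on the other classes. A hook with these
differences has exactly $m$ nonnegative beads, all in the class of $0$, and exactly $n$
negative gaps, all in the class of $-1$. This proves (1).

Part (2) follows from \eqref{factor} and the bialternant formula for Schur functions.

The hook lengths of $\kappa(\sigma,\tau)$ in the rectangle $(n^m)$ are congruent to $1$
modulo $p$. In a column to the right of the rectangle, the hook lengths are the positive
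numbers $p(\sigma_i+m-i)-a$ for a fixed nonnegative gap $a$. Either none of them is
divisible by $p$, or they are $p$ times the hook lengths in a column of $\sigma$. The
rows below the rectangle are related to $\tau$ in the same way. So (3) follows from
Fayers' theorem.
\end{proof}

Since $p>2$, every partition of size at most $2$ is Carter, and distinct partitions have
non-isomorphic Specht modules \cite[Corollary~13.17]{Ja78}. Blocks of $\kk\fS_d$ are
determined by $p$-cores. Hence
\begin{equation}\label{small}
\kappa(\sigma,\tau)\text{ is isolated whenever }|\sigma|+|\tau|\leq2.
\end{equation}
We write $\bS=\bS_\kappa$.

\subsection{Frobenius twists}\label{twists}
We need isolated partitions of unbounded size.

\begin{prop}\label{higher}
For $s\geq1$ and $0\leq j<p^s$, the partition
$$\kappa_{s,j}=\kappa\big((p^s-1)\varrho_m+(j^m),\ (p^s-1)\varrho_n+(j^n)\big)$$
is isolated, and $\bS_{\kappa_{s,j}}\cong\bS_{\kappa_{s,0}}\otimes\chi^j$.
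\end{prop}

\begin{proof}
By Lemmas~\ref{isolated} and \ref{blocks}(2), for $k=1,2$ the polynomial module
$\bS\otimes W^{\otimes k}$ is a direct sum of modules $\bS_\nu$ with $\nu$ as in
\eqref{small}. For $k=1$ there are two distinct such $\nu$, and both contain $\kappa$. By
the Pieri rule, $\bS\otimes W$ is therefore a summand of $\bS\otimes V^{\otimes p}$. Fix an
inclusion $\iota_1$ and a retraction $\pi_1$.

For a map $f:\bS\otimes X\to\bS\otimes Y$, let
$f_{[k]}:\bS\otimes W^{\otimes k}\otimes X\to\bS\otimes W^{\otimes k}\otimes Y$ be $f$
acting on the outer factors. Define an inclusion
$\iota_k:\bS\otimes W^{\otimes k}\to\bS\otimes V^{\otimes pk}$ and a retraction $\pi_k$ by
the case $l=1$ of the formulas
$$\iota_{k+l}=(\iota_k\otimes1)(\iota_l)_{[k]},\qquad
\pi_{k+l}=(\pi_l)_{[k]}(\pi_k\otimes1).$$
The formulas then hold for all $l$. Let $\cE_k$ be the set of
$g\in\End_{\tG}(W^{\otimes k})$ such that $\iota_k(1\otimes g)\pi_k$ is a diagram map of
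type $\GL$. It is a subspace closed under composition. By Lemma~\ref{isolated}, it is the
whole endomorphism algebra for $k=1,2$.

We claim that $\cE_k\otimes\cE_l\subset\cE_{k+l}$. Let $g\in\cE_k$ and $g'\in\cE_l$, and put
$h=\iota_l(1\otimes g')\pi_l$ and $d=|\kappa|$. The block of $\kk\fS_d$ containing
$S^\kappa$ is a matrix algebra. So $e_\kappa\kk\fS_{d+pl}e_\kappa=e_\kappa Z$, where $Z$
is the centralizer of $\kk\fS_d$. By Olshanski's theorem
\cite[Proposition~2.1.1]{Kl05}, $Z$ is generated by the center of $\kk\fS_d$, the
permutations of the last $pl$ letters, and the last $pl$ Jucys--Murphy elements. Thus $h$
is a noncommutative polynomial in the permutations of $V^{\otimes pl}$ and the operators
$\Omega_a$, where $\Omega_a$ is the Casimir tensor of $\mathfrak{gl}(V)$ acting on $\bS$ and
the $a$-th copy of $V$.

This polynomial defines an endomorphism $h_X$ of $X\otimes V^{\otimes pl}$ for every
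$\mathfrak{gl}(V)$-module $X$, naturally in $X$. For $X=\bS\otimes W^{\otimes k}$ it equals
$h_{[k]}$, because $\mathfrak{gl}(V)$ annihilates $W$. For $X=\bS\otimes V^{\otimes pk}$ it
is a diagram map $h'$. By naturality,
$$\iota_{k+l}(1\otimes g\otimes g')\pi_{k+l}
=(\iota_k\otimes1)\,h_{[k]}\,\big((1\otimes g)\pi_k\otimes1\big)
=h'\circ\big(\iota_k(1\otimes g)\pi_k\otimes1\big).$$
This proves the claim.

By classical Schur duality \cite{DP76}, the algebra $\End_{\tG}(W^{\otimes k})$ is
generated by endomorphisms of one factor or of two adjacent factors. Hence it equals
$\cE_k$ for every $k$.

Write $\kappa_{s,j}=\kappa(\sigma,\tau)$. The Weyl module of $\GL_m$ with highest weight
$\sigma$ is a Steinberg module tensored with a character, so it is tilting. As $\sigma$ is
$p$-regular, it is a summand of $V_0^{\otimes|\sigma|}$ \cite{Do93}. The same applies to
$\tau$. It follows that there is an idempotent $e$ in the group algebra of a symmetric
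group whose image on tensor space has character
$s_\kappa(V)s_\sigma(x^p)s_\tau(y^p)=s_{\kappa_{s,j}}(V)$. By \eqref{chare}, $e$
annihilates the Specht modules of all hooks other than $\kappa_{s,j}$, and does not
annihilate $S^{\kappa_{s,j}}$.

The numbers $\sigma_i+m-i$ are $j,j+p^s,\ldots,j+(m-1)p^s$. So the hook lengths in a
column of $\sigma$ are congruent to each other modulo $p^s$, and are not divisible by
$p^s$. Hence $\sigma$ is Carter, and so is $\tau$. By Lemma~\ref{blocks}(3),
$S^{\kappa_{s,j}}$ is irreducible. Therefore $\kappa_{s,j}$ is isolated. The last
assertion follows by comparing characters.
\end{proof}

\subsection{Diagram maps up to a tensor factor}

\begin{prop}\label{fraction}
Let $g:X\to Y$ be a $G$-homomorphism between tensor spaces. Then there is an isolated
partition $\nu$ such that $\id_{\bS_\nu}\otimes g$ is a diagram map.
\end{prop}

\begin{proof}
Let $J$ be a positive integer, take $p^s>2J$, and put $C=\bS_{\kappa_{s,J}}$. Suppose that
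$E$ is a $\tG$-module such that $E\otimes\chi^J$ and $E^*\otimes\chi^J$ are polynomial. Then
$C\otimes E\cong\bS_{\kappa_{s,0}}\otimes(E\otimes\chi^J)$ is polynomial. For polynomial
modules $F$ we have
\begin{align*}
\Hom_{\tG}(C\otimes E,F)&\cong\Hom_{\tG}(\bS_{\kappa_{s,2J}},F\otimes E^*\otimes\chi^J),\\
\Hom_{\tG}(F,C\otimes E)&\cong\Hom_{\tG}(F\otimes E^*\otimes\chi^J,\bS_{\kappa_{s,2J}}).
\end{align*}
So $C\otimes E$ is projective and injective among polynomial modules. A projective
polynomial module embeds in a direct sum of tensor powers of $V$, since the Schur
superalgebra acts faithfully on tensor space. Hence $C\otimes E$ is a summand of such a
sum. For large $J$, all this applies to any prescribed finite set of modules $E$.

We show next that, for given tensor spaces $X$, $Y$ and large $J$,
\begin{equation}\label{allmaps}
\text{every $\tG$-homomorphism $C\otimes X\to C\otimes Y$ is a diagram map.}
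\end{equation}
By adjunction we may assume $X=V^{*\otimes a}$ and $Y=V^{*\otimes b}$. The homomorphism
factors through a direct sum $F$ of tensor powers of $V$, because $C\otimes X$ is a summand
of one. The two factors are adjoint to maps $C\to F\otimes V^{\otimes a}$ and
$F\otimes V^{\otimes b}\to C$. These are diagram maps by Lemma~\ref{isolated}. This proves
\eqref{allmaps}, and with it the proposition in type $\GL$.

In type $\OSp$, we may assume $Y=\kk$ by adjunction. For a $G$-invariant functional $f$ on
a $\tG$-module, let $\tilde f$ be the $\tG$-homomorphism to $\kk[\tG]$ given by
$\tilde f(v)(h)=f(hv)$. Its image consists of functions which are invariant under left
multiplication by $G$.

Let $\mathcal F$ be the affine superscheme of nondegenerate even supersymmetric forms on
$V$. Since $p\neq2$, every family of such forms is \'etale locally isomorphic to $B$. Thus
$h\mapsto B(h\,\cdot,h\,\cdot)$ is a $G$-torsor $\tG\to\mathcal F$, and the invariant
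functions form $\kk[\mathcal F]$. This algebra is generated by the matrix entries of the
form and of its inverse. Consequently there are a tensor space $Z$ and a diagram map
$b:Z\to\kk$ with $\tilde g(X)\subset\tilde b(Z)$. Here $b$ is a sum of tensor products of
copies of $B$ and of the dual form.

For large $J$, the surjection $C\otimes Z\to C\otimes\tilde b(Z)$ splits by the first
paragraph. So $\id_C\otimes\tilde g=(\id_C\otimes\tilde b)\circ f$ for some
$\tG$-homomorphism $f:C\otimes X\to C\otimes Z$, which is a diagram map by
\eqref{allmaps}. Evaluating functions at the identity gives
$\id_C\otimes g=(\id_C\otimes b)\circ f$.
\end{proof}

\section{Schur--Brauer duality on a tensor ideal}\label{sec3}

\subsection{Induction from the even subgroup}
Write $\ind=\ind_{G_{\ev}}^G$, and let $\g_1$ be the odd part of the Lie superalgebra of
$G$. The following facts come from the decomposition
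$\kk[G]\cong\kk[G_{\ev}]\otimes\Ex\g_1^*$ of \cite{Ma05}. The functor $\ind$ is exact. The
$G$-algebra $\Lambda=\ind\kk$ is an exterior algebra, and its maximal ideal $\mathfrak m$
satisfies $\mathfrak m/\mathfrak m^2\cong\g_1^*$. The $\Lambda$-module $\ind E$ is free with
fibre $E$. In particular it has a $G_{\ev}$-filtration with layers
$\Ex^i\g_1^*\otimes E$.

Conversely, let $Y$ be a $G$-equivariant free $\Lambda$-module. The map
$Y\to\ind(Y/\mathfrak mY)$ given by Frobenius reciprocity is $\Lambda$-linear, so it is an
isomorphism by Nakayama's lemma. We shall also use the tensor identity
$(\ind E)\otimes Y\cong\ind(E\otimes Y)$ for $G$-modules $Y$, and its analogues for other
pairs of subgroups.

Tensor spaces are tilting modules for $G_0$. So are the exterior powers of $V_0$, $V_1$
and their duals, and every indecomposable tilting $G_0$-module is a summand of a tensor
product of these exterior powers \cite{Do93,AR96}.

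\begin{lem}\label{induced}
\begin{itemize}
\item[(1)] We have $(\ind E)^*\cong\ind(E^*)$. In particular, there is a nonzero
$G$-homomorphism $\int:\Lambda\to\kk$.
\item[(2)] As a $G$-module, $\bS\otimes\bS^*$ is induced from $G_{\ev}$. Hence
$\bS\otimes Y$ is a summand of an induced module for every $G$-module $Y$.
\end{itemize}
\end{lem}

\begin{proof}
The dual of a free $\Lambda$-module is free. The fibre of $(\ind E)^*$ is
$E^*\otimes\Ex^{\mathrm{top}}\g_1$, and $\Ex^{\mathrm{top}}\g_1$ is trivial in both types.
This proves (1).

Write $\mathfrak{gl}(V)=\g_-\oplus\mathfrak{gl}(V)_0\oplus\g_+$ with
$\g_-=V_0^*\otimes V_1$. Let $K\subset\bS$ be the component of largest degree in the
variables $x_i$. It is annihilated by $\g_+$, so $\bS=U(\g_-)K$ by simplicity. By
\eqref{factor} we have $\dim\bS=2^{mn}\dim K$. Hence $\bS\cong\Ex\g_-\otimes K$ as a
$\tG_{\ev}$-module. Similarly $\bS^*=U(\g_+)K^*$.

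Applying first $U(\g_+)$ and then $U(\g_-)$, we see that $K\otimes K^*$ generates
$\bS\otimes\bS^*$. Dually, the natural map
$$\bS\otimes\bS^*\longrightarrow\ind_{\tG_{\ev}}^{\tG}(K\otimes K^*)$$
is injective. It is bijective by dimension. This settles type $\GL$.

In type $\OSp$, both $\g_1$ and $\mathfrak{gl}(V)_1/\g_1$ are isomorphic to the self-dual
$G_{\ev}$-module $\g_-$. Filter the right-hand side by the powers of the kernel of the
surjection of exterior algebras $\ind_{\tG_{\ev}}^{\tG}\kk\to\Lambda$. The layers are free
over $\Lambda$, so they are the modules $\ind E_j$ with
$E_j=\Ex^j\g_-\otimes K\otimes K^*$. All the modules $\Ex^i\g_1^*\otimes E_j$ are
$G_{\ev}$-summands of $\bS\otimes\bS^*$, hence tilting for $G_0$. Therefore
$$\Ext^1_G(\ind E_j,\ind E_k)=\Ext^1_{G_{\ev}}(\ind E_j,E_k)=0,$$
and the filtration splits.

The last assertion holds because $\bS$ is a summand of $\bS\otimes\bS^*\otimes\bS$.
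\end{proof}

\subsection{Splitting by Steinberg modules}
Let $\rho_0$ be the half sum of the positive roots of $G_0$. Since $p$ is odd,
$(p^r-1)\rho_0$ is a weight of $G_0$. Let $\St_r$ be the simple module with this highest
weight. It is self-dual and tilting \cite[II.3.18]{Jan03}.

For $\Gamma=G_{\ev}$ or $G$, let $\cP_r(\Gamma)$ be the class of summands of the modules
$\ind_{G_0}^\Gamma(\St_r\otimes T)$, where $T$ is a tilting $G_0$-module. Put
$\cP_r=\cP_r(G)$. This class is stable under tensoring with tensor spaces, and in type
$\GL$ also under tensoring with $\chi^{\pm1}$.

\begin{lem}\label{split}
Fix a short exact sequence $\Sigma$ of $\Gamma$-modules, and a subquotient $A$ of a
$\Gamma$-module $A'$. For all sufficiently large $r$, the following hold for every
$P\in\cP_r(\Gamma)$ and every $\Gamma$-module $Y$.
\begin{itemize}
\item[(1)] The sequence $P\otimes\Sigma$ splits, and the sequences
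$\Hom_\Gamma(P,Y\otimes\Sigma)$ and $\Hom_\Gamma(Y\otimes\Sigma,P)$ are exact.
\item[(2)] If $P$ is a summand of $Y\otimes A$, then it is a summand of $Y\otimes A'$.
\end{itemize}
\end{lem}

\begin{proof}
Let $E$ be a $G_0$-module. For large $r$, the s um of $(p^r-1)\rho_0$ and any weight of $E$
is dominant. Then $\St_r\otimes E$ has a good filtration by Kempf vanishing, and so
$\Ext^1_{G_0}(\St_r,\St_r\otimes E)=0$. It follows that $\St_r\otimes\Sigma$ splits over
$G_0$ for large $r$. By the tensor identity, $P\otimes\Sigma$ splits over $\Gamma$. So
does $P^*\otimes\Sigma$, since $P^*$ is a summand of $P^*\otimes P\otimes P^*$. This proves
(1).

For (2), write $A$ as a quotient of a submodule $A''\subset A'$, and apply (1) to the two
associated sequences. The inclusion $P\to Y\otimes A$ lifts to $Y\otimes A''$, and the
retraction $Y\otimes A''\to Y\otimes A\to P$ extends to $Y\otimes A'$.
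\end{proof}

\subsection{Double centralizer property}

\begin{thm}\label{duality}
For all sufficiently large $r$, the following hold for every $P\in\cP_r$.
\begin{itemize}
\item[(1)] The module $P$ is a summand of a tensor space.
\item[(2)] Every $G$-homomorphism between tensor spaces which factors through $P$ is a
diagram map.
\end{itemize}
\end{thm}

\begin{proof}
(1) Let $E\in\cP_r(G_{\ev})$ be indecomposable. The module $\ind_{G_0}^{G_{\ev}}\kk$ is
$\kk$ or $\kk\oplus\det V_0$. So $E$ is a summand of a tensor product of exterior powers of
$V_0$, $V_1$ and their duals. There are only finitely many such exterior powers, and each
is a $G_{\ev}$-quotient of a tensor space. For large $r$, Lemma~\ref{split}(2) allows us
to replace them by tensor spaces, one at a time. Thus $E$ is a $G_{\ev}$-summand of a
tensor space $X$, and $\ind E$ is a summand of $X\otimes\Lambda$. Since $\Lambda$ is a
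subquotient of a tensor space, a further application of Lemma~\ref{split}(2) proves (1).

(2) Let $\mathsf j:V^*\otimes V\to\kk$ be the evaluation map composed with $1\otimes z$. It
is $G_{\ev}$-invariant. Let $\mathsf j_k:(V^*\otimes V)^{\otimes k}\to\Lambda$ be the
$G$-homomorphism corresponding to $\mathsf j^{\otimes k}$. It is the product in $\Lambda$
of $k$ copies of $\mathsf j_1$.

The multilinear invariants of $\GL_m$, $\mathrm O_m$ and $\mathrm{Sp}_n$ are spanned by
complete contractions \cite{DP76}. The contractions of $V_0$ and of $V_1$ are linear
combinations of $\mathsf j$ and the evaluation map. By Frobenius reciprocity, every
$G$-homomorphism $X\to Y\otimes\Lambda$, with $X$ and $Y$ tensor spaces, therefore has the
form
\begin{equation}\label{evenFFT}
\sum_k(\id_Y\otimes\mathsf j_k)\circ f_k,\qquad
f_k:X\to Y\otimes(V^*\otimes V)^{\otimes k}\text{ a diagram map.}
\end{equation}
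The same is then true if $Y$ is the image of a diagram idempotent.

By (1) and Lemma~\ref{split}(1), we can fix a nonzero $G$-module $Q$ such that $Q$ and
$Q\otimes\Lambda$ are both summands of tensor spaces. Consider the four homomorphisms
\begin{gather*}
\id_Q,\qquad Q\to Q\otimes\Lambda,\qquad
Q\otimes\Lambda\otimes V^*\otimes V\to Q\otimes\Lambda,\qquad Q\otimes\Lambda\to Q.
\end{gather*}
The last three are given by the unit of $\Lambda$, by multiplication with $\mathsf j_1$,
and by $\int$. Extend all four by zero to maps between tensor spaces. Let $C'$ be the
tensor product of the four modules provided by Proposition~\ref{fraction}, and put
$C=C'\otimes Q$.

Then $C$ is a nonzero image of a diagram idempotent, and the other three maps become
diagram maps when $Q$ is replaced by $C$. Composing them, with the multiplication map used
$k$ times, we find that
\begin{equation}\label{allk}
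\id_C\otimes\big({\textstyle\int}\circ\,\mathsf j_k\big)
\text{ is a diagram map for every }k\geq0.
\end{equation}

Now take $r$ so large that Lemma~\ref{split}(1) applies to the sequence defined by the
surjection
$$\ev_C\otimes{\textstyle\int}:C^*\otimes C\otimes\Lambda\to\kk.$$
By adjunction, it suffices to consider a homomorphism $g:X\to\kk$ which factors through
some $P\in\cP_r$. The map $P\to\kk$ lifts along this surjection. Hence $g$ lifts to a
homomorphism $X\to C^*\otimes C\otimes\Lambda$. By \eqref{evenFFT},
$$g=\ev_C\circ\sum_k\Big(\id_{C^*}\otimes\id_C\otimes
\big({\textstyle\int}\circ\,\mathsf j_k\big)\Big)\circ f_k$$
with diagram maps $f_k$. This is a diagram map by \eqref{allk}.
\end{proof}

A primitive idempotent $e\in\cB_d$ is called \emph{admissible} if $d\geq|\kappa|$ and $e$
is conjugate to a term in a decomposition of $e_\kappa\in\cB_d$ into orthogonal primitive
idempotents. In that case $eV^{\otimes d}$ is a summand of
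$\bS\otimes V^{\otimes(d-|\kappa|)}$.

\begin{cor}\label{primitive}
For all sufficiently large $r$, the following hold for every indecomposable $P\in\cP_r$.
\begin{itemize}
\item[(1)] If $e\in\cB_d$ is primitive and $P$ is a summand of $eV^{\otimes d}$, then
$P=eV^{\otimes d}$.
\item[(2)] In type $\OSp$, we have $P\cong eV^{\otimes d}$ for some $d$ and some admissible
$e$. In type $\GL$, the same holds for $P\otimes\chi^j$ for all sufficiently large $j$.
\end{itemize}
\end{cor}

\begin{proof}
By Theorem~\ref{duality}, a projection of $eV^{\otimes d}$ onto $P$ lies in the image of
the local algebra $e\cB_de$. This proves (1).

The trivial module is a quotient of $\bS\otimes\bS^*$. By Theorem~\ref{duality}(1) and
Lemma~\ref{split}(2), $P$ is a summand of some
$\bS\otimes V^{\otimes a}\otimes V^{*\otimes b}$. In type $\OSp$ we may take $b=0$.

In type $\GL$, fix $j_0$ such that $V^*\otimes\chi^{j_0}$ is polynomial. For $j\geq bj_0$,
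the module $P\otimes\chi^j$ is a summand of
$$\bS\otimes V^{\otimes a}\otimes(V^*\otimes\chi^{j_0})^{\otimes b}
\otimes\chi^{\otimes(j-bj_0)}.$$
By Lemma~\ref{split}(2), we may replace each factor $V^*\otimes\chi^{j_0}$ and each factor
$\chi$ by a direct sum of tensor powers of $V$. In both types, (2) now follows from (1)
and the Krull--Schmidt theorem.
\end{proof}

\subsection{Comparison with classical groups}\label{classical}
Put $\mathsf G_N=\GL_N$ and $w_\nu=s_\nu$ in type $\GL$. In type $\OSp$, put
$$\mathsf G_N=\SO_N,\qquad w_\nu=\det(h_{\nu_i-i+j}-h_{\nu_i-i-j}).$$
Let $N>2d$ and $N\equiv m-n\pmod p$. For $|\nu|\leq d$, the character of the Weyl module
$\Delta(\nu)$ of $\mathsf G_N$ is $w_\nu(\kk^N)$. Moreover
$\cB_d\cong\End_{\mathsf G_N}((\kk^N)^{\otimes d})$ by \cite{DP76,DH09}. Thus
$$e\longmapsto T_e=e(\kk^N)^{\otimes d}$$
matches the conjugacy classes of primitive idempotents with the indecomposable summands
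of $(\kk^N)^{\otimes d}$, all of which are tilting modules.

The idempotent $e$ is admissible if and only if $T_e$ is a summand of the tilting module
with character $(s_\kappa h_1^{d-|\kappa|})(\kk^N)$. So admissibility can be read off from
tilting characters.

\begin{prop}\label{transfer}
Let $e\in\cB_d$ be an idempotent. The multiplicities $(T_e:\Delta(\nu))$ do not depend on
the choice of $N$, and
\begin{equation}\label{che}
\ch(eV^{\otimes d})=\sum_\nu(T_e:\Delta(\nu))\,w_\nu(V).
\end{equation}
\end{prop}

\begin{proof}
In type $\GL$, this is \eqref{chare}, with $(T_e:\Delta(\nu))=\dim eS^\nu$.

In type $\OSp$, lift $e$ to an idempotent $\tilde e(u)$ of the Brauer algebra over
$\mathbb O[[u]]$ with parameter $m-n+u$. Let $V'$ be either $V$ or $\kk^N$. Its
superdimension is $m-n+a$ with $a\in p\mathbb Z$. Then $\tilde e(a)$ acts on the
$\mathbb O$-form of $V'^{\otimes d}$, and lifts the action of $e$.

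Let $h$ be an element of the diagonal torus. The supertrace of a Brauer diagram composed
with $h^{\otimes d}$ is a product of factors $\str(h^k)$, one for each loop in the closure
of the diagram. Here $k\geq0$ is the absolute value of the winding number of the loop. The
sum of these numbers is at most $d$, and $\str(h^0)=m-n+a$. Replacing $h$ by $zh$ turns
supercharacters into characters. We obtain power series $c_\nu(u)\in\mathbb O[[u]]$,
independent of $V'$, such that
$$\ch(eV'^{\otimes d})=\sum_{|\nu|\leq d}c_\nu(a)\,w_\nu(V').$$

For $V'=\kk^N$, the value $c_\nu(a)$ is $(T_e:\Delta(\nu))$. It is a nonnegative integer,
bounded by the coefficient of $w_\nu$ in $h_1^d$. Letting $N$ vary, we see that $c_\nu$
takes some value at infinitely many points of $p\mathbb O$. By the Weierstrass preparation
theorem it is constant. Setting $a=0$ gives \eqref{che}.
\end{proof}

\section{Irreducible characters}\label{sec4}

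\subsection{Weights and Verma modules}\label{weights}
Let $H\subset G_0$ be the diagonal torus and $\sX$ its weight lattice. It has a standard
basis consisting of weights $\epsilon_i$ of $V_0$ and weights $\delta_j$ of $V_1$. Let
$\gamma$ be the sum of all these basis elements. In type $\GL$, the weight of $\chi$ is
$p\gamma$.

Fix an injective homomorphism $\hgt:\sX\to\mathbb R$ which is positive and decreasing
along the sequence
$$\epsilon_1,\ldots,\epsilon_m,\delta_1,\ldots,\delta_n\quad(\text{type }\GL),\qquad
\delta_1,\ldots,\delta_{n/2},\epsilon_1,\ldots,\epsilon_{\lfloor m/2\rfloor}
\quad(\text{type }\OSp).$$
It defines the sets $R_0^+$ and $R_1^+$ of positive even and odd roots, with half sums
$\rho_0$ and $\rho_1$. Put $\rho=\rho_0-\rho_1$. We write $\lambda\leq\mu$ if
$\mu-\lambda$ is a sum of positive roots. The \emph{top weight} of a nonzero character is
its weight of largest height. Writing $\x^\mu$ for formal exponentials, set
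$$\sD=\frac{\prod_{\alpha\in R_0^+}(1-\x^{-\alpha})}
{\prod_{\alpha\in R_1^+}(1+\x^{-\alpha})},$$
expanded as a power series in the $\x^{-\alpha}$.

The distribution algebra has a triangular decomposition
$\Dist(G)=\Dist(U^-)\Dist(H)\Dist(U^+)$ with PBW bases \cite{BK03,SW08}. For
$\mu\in\sX$, let $M(\mu)$ be its Verma module, which has character $\sD^{-1}\x^\mu$. Let
$L(\mu)$ be the simple quotient. Every simple $G^\circ$-module is one of the $L(\mu)$. We
have
\begin{equation}\label{verma}
\sD^{-1}\x^\mu=\sum_{\lambda\leq\mu}[M(\mu):L(\lambda)]\,\ch L(\lambda).
\end{equation}
This system is unitriangular, and intervals for $\leq$ are finite. So each weight
multiplicity of each $L(\lambda)$ is determined by finitely many of the coefficients.

\subsection{Frobenius kernels}
Let $G_r$ and $G_{0,r}$ be the $r$-th Frobenius kernels of $G$ and $G_0$, for $r\geq1$.
The baby Verma module $Z_r(\mu)$ for $G_rH$ has a simple quotient $L_r(\mu)$, and
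\begin{equation}\label{baby}
\sD\ch Z_r(\mu)=\x^\mu\prod_{\alpha\in R_0^+}(1-\x^{-p^r\alpha}),\qquad
\ch Z_r(\mu)^*=\ch Z_r(2p^r\rho_0-2\rho-\mu).
\end{equation}
The injective hull $Q_r(\lambda)$ of $L_r(\lambda)$ satisfies the usual reciprocity law
\begin{equation}\label{BGG}
\ch Q_r(\lambda)=\sum_{\mu\geq\lambda}[Z_r(\mu):L_r(\lambda)]\,\ch Z_r(\mu).
\end{equation}
Indeed, $Q_r(\lambda)$ is injective over $U_r^+H$. The injective hull of $\mu$ over this
group has character $\ch Z_r(\mu)$, and it occurs with multiplicity
$\dim\Hom_{G_rH}(Z_r(\mu),Q_r(\lambda))$.

\begin{lem}\label{periodic}
Let $\lambda\leq\mu$, and suppose that $p^t\hgt(\alpha)>\hgt(\mu-\lambda)$ for all positive
roots $\alpha$, where $t\geq1$. Then for all $r\geq t$ and $\eta\in p^t\sX$,
$$[M(\mu):L(\lambda)]=[Z_r(\mu+\eta):L_r(\lambda+\eta)].$$
\end{lem}

\begin{proof}
Let $0\leq\beta\leq\mu-\lambda$. The spaces $\Dist(U^\pm)_{\pm\beta}$ lie in
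$\Dist(G_t)$. So the Shapovalov pairing between them takes values in $\Dist(H_t)$, on which
$\xi$ and $\xi+\eta$ agree for every $\xi\in\sX$. The rank of this pairing at $\xi$ equals
both $\dim L(\xi)_{\xi-\beta}$ and $\dim L_r(\xi+\eta)_{\xi+\eta-\beta}$. The corresponding
weight spaces of $M(\xi)$ and $Z_r(\xi+\eta)$ also have equal dimensions. The two
multiplicities are therefore determined by the same unitriangular system.
\end{proof}

\begin{lem}\label{restrict}
Fix a $G_0$-module $E$. For all sufficiently large $r$, every indecomposable summand $Y$
of $I=\ind_{G_0}^{G^\circ}(\St_r\otimes E)$ satisfies $Y^*|_{G_rH}\cong Q_r(\xi)$ for some
$\xi\in\sX$.
\end{lem}

\begin{proof}
The restriction of $I$ to $G_rH$ is $\ind_{G_{0,r}H}^{G_rH}(\St_r\otimes E)$, since both are
free over the same exterior algebra with the same fibre. The module $\St_r$ is injective
over $G_{0,r}H$ \cite[II.10.2]{Jan03}. Hence $I$ is injective over $G_rH$. So is $I^*$, by
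the argument of Lemma~\ref{induced}(1). It remains to prove
$\End_{G_rH}(I)=\End_{G^\circ}(I)$. By Frobenius reciprocity, it is enough to show that
$G_0$ acts trivially on $\Hom_{G_{0,r}}(I,\St_r\otimes E)$.

This space has the same character as $\Hom_{G_{0,r}}(\St_r,\St_r\otimes F)$, where
$F=\Ex\g_1\otimes E^*\otimes E$. The module $\St_r\otimes F$ is filtered by the baby Verma
modules of $G_{0,r}H$ with highest weights $(p^r-1)\rho_0+\xi$, where $\xi$ runs over the
weights of $F$. As $\St_r$ is simple and projective over $G_{0,r}$, only the terms with
$\xi\in p^r\sX$ contribute, and each contributes the weight $\xi$. For large $r$ this
forces $\xi=0$. A $G_0$-module whose only weight is zero is trivial.
\end{proof}

\subsection{The character formula}
For positive integers $t$, $r$, $c$ and $\xi\in\sX$, put
$$\xi^\dagger=(p^r+p^t)\rho_0+cp^t\gamma-2\rho-\xi.$$
For a primitive idempotent $e\in\cB_d$, let $\ch_e$ denote the right-hand side of
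\eqref{che}. It is defined in terms of the tilting module $T_e$ of the classical group
$\mathsf G_N$.

\begin{thm}\label{main}
Let $\lambda\leq\mu$ be weights. Choose $t$ sufficiently large, and then $r$ sufficiently
large. In type $\OSp$ put $c=1$; in type $\GL$ choose $c$ sufficiently large, after $t$
and $r$.
\begin{itemize}
\item[(1)] For some $d$, there is an admissible $e\in\cB_d$ such that $\ch_e$ has top
weight $\lambda^\dagger$.
\item[(2)] For every such $e$, we have
$$[M(\mu):L(\lambda)]=\sum_\nu a_\nu(\mu^\dagger)\,(T_e:\Delta(\nu)),$$
where $a_\nu(\xi)\in\mathbb Z$ is the coefficient of $\x^\xi$ in $\sD\,w_\nu(V)$.
\end{itemize}
\end{thm}

\begin{proof}
We first fix the parameters. Until further notice, $c=1$. Let $\Xi$ be the finite set of
weights
$$(p^t-1)\rho_0+p^t\gamma-\lambda+\beta,\qquad \beta\geq0,\quad
\hgt(\beta)\leq\hgt(2\rho_1).$$
Take $t$ so large that Lemma~\ref{periodic} applies and all weights in $\Xi$ are dominant
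for $G_0$.

In type $\OSp$ with $m$ even, let $\varsigma\in\mathrm O_m$ be a reflection which
normalizes $H$ and changes only the sign of $\epsilon_{m/2}$. It preserves the positive
roots. The coefficient of $\epsilon_{m/2}$ in $\lambda^\dagger$ is $p^t$ plus a constant
independent of $t$ and $r$. In this case we also require that
\begin{equation}\label{separate}
\hgt(\varsigma\lambda^\dagger)<\hgt(\mu^\dagger).
\end{equation}

Write $T(\xi)$ for the indecomposable tilting $G_0$-module of highest weight $\xi$, and put
$E=\bigoplus_{\xi\in\Xi}T(\xi)$. Take $r\geq t$ so large that Corollary~\ref{primitive}
holds and Lemma~\ref{restrict} applies to $I=\ind_{G_0}^{G^\circ}(\St_r\otimes E)$.

\smallskip
\emph{Step 1.} Let $Y$ be an indecomposable summand of $I$ with top weight
$\lambda^\dagger$, and let $P$ be an indecomposable summand of $\ind_{G^\circ}^GY$. Then
$P\in\cP_r$. We claim that $P$ has top weight $\lambda^\dagger$, and that the coefficient
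of $\x^{\mu^\dagger}$ in $\sD\ch P$ is $[M(\mu):L(\lambda)]$.

Put $\eta=(p^r-p^t)\rho_0-p^t\gamma\in p^t\sX$, so that
$2p^r\rho_0-2\rho-(\xi+\eta)=\xi^\dagger$. By Lemma~\ref{restrict}, \eqref{baby} and
\eqref{BGG}, comparison of top weights gives $Y^*|_{G_rH}\cong Q_r(\lambda+\eta)$. Hence
$$\sD\ch Y=\prod_{\alpha\in R_0^+}(1-\x^{-p^r\alpha})
\sum_{\xi\geq\lambda}[Z_r(\xi+\eta):L_r(\lambda+\eta)]\,\x^{\xi^\dagger}.$$
By the choice of $t$, only the constant term of the product contributes to the coefficient
of $\x^{\mu^\dagger}$. By Lemma~\ref{periodic}, this coefficient is $[M(\mu):L(\lambda)]$.

In type $\GL$ we have $G=G^\circ$. In type $\OSp$ with $m$ odd we have
$G=G^\circ\times\{\pm1\}$. In these cases $P$ restricts to $Y$. In the remaining case, $P$
restricts to $Y\oplus Y^\varsigma$. All weights of $Y^\varsigma$ are
$\leq\varsigma\lambda^\dagger$. By \eqref{separate}, they affect neither the top weight nor
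the coefficient in question. This proves the claim.

\smallskip
\emph{Step 2.} Let $\xi\in\Xi$ be the weight with $\beta=0$. The module
$\ind_{G_0}^{G^\circ}(\St_r\otimes T(\xi))$ has top weight
$$(p^r-1)\rho_0+\xi+2\rho_1=\lambda^\dagger.$$
So modules $Y$ and $P$ as in Step~1 exist. In type $\GL$, passing from $c=1$ to a general
$c$ amounts to tensoring with $\chi^{(c-1)p^{t-1}}$. Part (1) now follows from
Corollary~\ref{primitive}(2) and Proposition~\ref{transfer}.

\smallskip
\emph{Step 3.} Let $e$ be any idempotent as in (1). Put $X=eV^{\otimes d}$ in type $\OSp$,
and $X=eV^{\otimes d}\otimes\chi^{-(c-1)p^{t-1}}$ in type $\GL$. We can then continue to use
the notation for $c=1$. Let $Y$ be an indecomposable $G^\circ$-summand of $X$ with top
weight $\lambda^\dagger$.

By Lemma~\ref{induced}(2), $Y$ is a summand of a module induced from $G_0$. Hence it is a
summand of $\ind_{G_0}^{G^\circ}(Y|_{G_0})$. The module $Y|_{G_0}$ is tilting. So $Y$ is a
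summand of $\ind_{G_0}^{G^\circ}T(\xi')$ for some summand $T(\xi')$ of $Y|_{G_0}$. This gives
$$\hgt(\xi')\leq\hgt(\lambda^\dagger),\qquad \lambda^\dagger\leq\xi'+2\rho_1.$$
These inequalities say that $\xi=\xi'-(p^r-1)\rho_0$ belongs to $\Xi$. Since $T(\xi')$ is a
summand of $\St_r\otimes T(\xi)$, the module $Y$ is a summand of $I$.

Let $P$ be an indecomposable $G$-summand of $X$ whose restriction has $Y$ as a summand. The
index of $G^\circ$ in $G$ is prime to $p$, so $P$ is a summand of $\ind_{G^\circ}^GY$. Thus
$P$ is as in Step~1. Corollary~\ref{primitive}(1) gives $X=P$. Part (2) follows from
Step~1 and Proposition~\ref{transfer}.
\end{proof}

By \cite{RW22}, each nonzero $(T_e:\Delta(\nu))$ is the value at $1$ of an antispherical
$p$-Kazhdan--Lusztig polynomial for the affine Weyl group attached to $\mathsf G_N$. The
conditions imposed on $e$ in Theorem~\ref{main} involve only such numbers (see
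\S\ref{classical}). Together with \eqref{verma}, the theorem therefore expresses all the
characters $\ch L(\lambda)$ in terms of these polynomials.

\subsection{The general linear case}\label{glcase}
Let $G=\tG$. Suppose that $\xi=\sum a_i\epsilon_i+\sum b_j\delta_j$ is dominant for $G_0$,
with $a_m\geq n$ and $b_n\geq0$. Put
$$\nu(\xi)=[(a_1-n,\ldots,a_m-n)\,|\,(b_1,\ldots,b_n)].$$
Every hook containing $(n^m)$ arises in this way, and we order these hooks by $\hgt(\xi)$.
By \eqref{factor},
\begin{equation}\label{kac}
\sD\,s_{\nu(\xi)}(V)=\sum_{w\in\fS_m\times\fS_n}\mathrm{sgn}(w)\,\x^{w(\xi+\rho_0)-\rho_0}.
\end{equation}

A primitive idempotent of $\kk\fS_d$ is admissible exactly when the corresponding simple
module $D$ has $S^\kappa$ as a composition factor of its restriction to $\fS_{|\kappa|}$. We
then call $D$ admissible. In that case, $[S^\nu:D]\neq0$ implies
$\nu\supset\kappa\supset(n^m)$, by the branching rule.

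\begin{cor}\label{typeA}
Let $\lambda\leq\mu$, and choose $t$, $r$, $c$ as in Theorem~\ref{main}. There is an
admissible simple module $D$ of a symmetric group such that $\nu(\lambda^\dagger)$ is the
highest hook $\nu$ with $[S^\nu:D]\neq0$. For every such $D$,
$$[M(\mu):L(\lambda)]=[S^{\nu(\mu^\dagger)}:D].$$
\end{cor}

\begin{proof}
If $e$ corresponds to $D$, then $(T_e:\Delta(\nu))=[S^\nu:D]$. The weight $\mu^\dagger$ is
dominant, and the only dominant weight on the right-hand side of \eqref{kac} is $\xi$. So
the statement is that of Theorem~\ref{main}.
\end{proof}

\begin{rem}
Let $m=n=1$, so that $\kappa=(1)$. For $\lambda=a\epsilon_1+b\delta_1$, the size $d$ of
$\nu(\lambda^\dagger)$ is congruent to $-(a+b)$ modulo $p$. The Specht modules
$S^{(d-k,1^k)}$ are irreducible if $p\nmid d$. If $p\mid d$, each of their composition
factors occurs in exactly two consecutive ones \cite[Theorem~24.1]{Ja78}. We recover the
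fact that $L(\lambda)$ occurs in $M(\lambda+\epsilon_1-\delta_1)$ if and only if
$p\mid a+b$.
\end{rem}

\section{Quantum general linear supergroups at roots of unity}\label{sec5}

\subsection{Quantum Schur superalgebras}
Let $\zeta\in\mathbb C$ be a primitive root of unity of odd order $\ell\geq3$. Let $\qU$ be
the specialization at $\zeta$ of the divided power form of $U_q(\mathfrak{gl}_{m|n})$, and
$\qU_0$ the subalgebra corresponding to $\mathfrak{gl}_m\oplus\mathfrak{gl}_n$. We use the
type $\GL$ notation of Section~\ref{sec4}. Modules are finite-dimensional of type $1$, with
weights in $\sX$ and with parity determined by the weight as before.

We need the following facts \cite{Mi06,DR11,EK13,DG14}. The algebra $\qU$ has a PBW basis,
and is free of rank $4^{mn}$ over $\qU_0$. For each dominant weight $\lambda$ of $\qU_0$,
the Kac module $K(\lambda)$ induced from the Weyl module has a simple head $L(\lambda)$,
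and these are all the simple modules. The product $\sD\ch K(\xi)$ is the right-hand side
of \eqref{kac}. Thus the numbers $[K(\mu):L(\lambda)]$ determine the irreducible
characters.

The Hecke algebra $\HH_d$ of $\fS_d$ with parameter $\zeta^2$ acts on $V^{\otimes d}$, and
$\qU$ maps onto its commutant, the quantum Schur superalgebra. This commutant is a flat
specialization of the generic one. The generic algebra is split semisimple, and its
irreducible characters are the $s_\nu(V)$ for the hooks $\nu$ of size $d$.

Let $S^\nu$ now denote the Specht module of $\HH_d$. Define $\kappa(\sigma,\tau)$ and
admissible simple modules as before, with $\ell$ in place of $p$.

\subsection{The character formula}

\begin{thm}\label{quantum}
Let $\lambda\leq\mu$ be dominant weights of $\qU_0$. For all sufficiently large $j$, there
is a unique admissible simple module $D$ of a Hecke algebra $\HH_d$ such that
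$\nu(\lambda+j\ell\gamma)$ is the lowest hook $\nu$ with $[S^\nu:D]\neq0$. Moreover,
$$[K(\mu):L(\lambda)]=[S^{\nu(\mu+j\ell\gamma)}:D].$$
\end{thm}

\begin{proof}
Formula \eqref{chare}, Lemma~\ref{isolated} and Lemma~\ref{blocks}(1),(2) hold with the
same proofs, using $\mathbb C[[q-\zeta]]$ for $\mathbb O$. Fayers' theorem \cite{Fa05} also
holds for $\HH_d$, where the valuation of a hook length now records only whether $\ell$
divides it. So all the modules $S^{\kappa(\sigma,\tau)}$ are irreducible. They are pairwise
non-isomorphic because $\ell>2$. Hence every $\kappa(\sigma,\tau)$ is isolated.

The module $\chi=L(\ell\gamma)$ is one-dimensional. By the above, Lemma~\ref{isolated}
applies to $\bS\otimes\chi^j$ for every $j\geq0$.

As in the proof of Lemma~\ref{induced}, the top component $K$ of $\bS$ gives a generating
subspace $K\otimes K^*$ of $\bS\otimes\bS^*$. Comparing dimensions, we get
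$\bS\otimes\bS^*\cong\qU\otimes_{\qU_0}(K\otimes K^*)$. By its character, $K$ is the
Steinberg module of $\qU_0$ tensored with a one-dimensional module. So it is projective
\cite{APW92}. Therefore $\bS\otimes Y$ is a projective $\qU$-module for every $Y$.

Let $L=L(\lambda)$. Since $\bS$ is a composition factor of $L\otimes L^*\otimes\bS$, it is a
composition factor of $L\otimes L'$ for some simple module $L'$. For large $j$, the highest
weights of $L'\otimes\chi^j$ and $L'^*\otimes\chi^j$ lie in the domain of $\xi\mapsto\nu(\xi)$.
So both modules are composition factors of tensor powers of $V$. A projective simple
composition factor is a submodule. Hence there are embeddings
$$\bS\otimes\chi^j\hookrightarrow L\otimes V^{\otimes a},\qquad
\bS\hookrightarrow L\otimes\chi^j\otimes V^{*\otimes b}.$$
By adjunction, the projective cover $P$ of $L\otimes\chi^j$ is a summand of both
$$\bS\otimes\chi^{2j}\otimes V^{*\otimes a}\qquad\text{and}\qquad\bS\otimes V^{\otimes b}.$$

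Put $d=|\kappa|+b$. An endomorphism of $V^{\otimes d}$ which factors through $P$ also factors
through the first of these two modules. It is therefore the $a$-fold partial trace of an
endomorphism of $V^{\otimes(d+a)}$ which factors through $\bS\otimes\chi^{2j}$. By
Lemma~\ref{isolated}, the latter comes from $\HH_{d+a}$.

Partial traces preserve the images of Hecke algebras. Indeed,
$\HH_k=\HH_{k-1}+\HH_{k-1}T_{k-1}\HH_{k-1}$, and the partial trace of the generator acting on
$V\otimes V$ is an endomorphism of the simple module $V$, hence a scalar. So every
endomorphism of $V^{\otimes d}$ which factors through $P$ comes from $\HH_d$.

As in Corollary~\ref{primitive}, it follows that $P\cong eV^{\otimes d}$ for an admissible
primitive idempotent $e$. Up to conjugacy, $e$ is the only primitive idempotent whose image
has $P$ as a summand, since the isomorphisms between two such images also come from
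$\HH_d$. Let $D$ be the simple module corresponding to $e$.

The module $P$ is also the projective cover of $L\otimes\chi^j$ over the quantum Schur
superalgebra. By Brauer reciprocity, the coefficient of $s_{\nu(\xi)}(V)$ in $\ch P$ is
$[K(\xi):L\otimes\chi^j]$. By \eqref{chare}, it is $[S^{\nu(\xi)}:D]$. Taking
$\xi=\mu+j\ell\gamma$ gives the formula. We also see that the lowest hook occurring is
$\nu(\lambda+j\ell\gamma)$.

For uniqueness, let $e'$ be any admissible idempotent. Then $e'V^{\otimes d}$ is projective.
Consider an indecomposable summand, with head $L(\xi)$. It maps onto $K(\xi)$, so all
weights of $K(\xi)$ are polynomial and $\nu(\xi)$ is defined. By Brauer reciprocity again,
$\nu(\xi)$ is the lowest hook in the character of this summand. If the lowest hook for $e'$
is $\nu(\lambda+j\ell\gamma)$, then $P$ is a summand of $e'V^{\otimes d}$, and $e'$ is
conjugate to $e$.
\end{proof}

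By Ariki's theorem \cite{Ar96}, the numbers $[S^\nu:D]$ in Theorem~\ref{quantum} are the
coefficients, at $q=1$, of a canonical basis vector in the level one Fock space of
$U_q(\widehat{\mathfrak{sl}}_\ell)$. By \cite{VV99}, they are values of parabolic
Kazhdan--Lusztig polynomials of affine type A.

\end{document}
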